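\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\cL}{\mathcal L}\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}\newcommand{\cN}{\mathcal N}
\newcommand{\SU}{\mathrm{SU}(2)}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[An exact criterion for point spectrum]{An exact criterion for point
spectrum of the almost Mathieu operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the spectral type of the supercritical almost Mathieu operator for
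every irrational frequency $\alpha$ and every phase $\theta$ with
$2\theta\notin\alpha\Z+\Z$. The spectrum is pure point if an explicit series
converges, and purely singular continuous if it diverges. This locates the
transition when frequency and phase resonances are both present, and decides
what happens at the transition itself. In particular we settle the line
$\lambda=e^{\beta(\alpha)}$ for every frequency and almost every phase, and we
show that localization can fail for $\ln\lambda>\beta(\alpha)+\delta(\alpha,\theta)$.
\end{abstract}
\maketitle

\section{Main results}

We study the almost Mathieu operator on $\ell^2(\Z)$,
\[
(H_{\lambda,\alpha,\theta}u)(n)=u(n+1)+u(n-1)+2\lambda\cos2\pi(\theta+n\alpha)u(n),
\]
with $\alpha\in\R\setminus\Q$ and $\lambda>1$. (A change of sign of $\lambda$
is a shift of $\theta$ by $1/2$.) Let $p_k/q_k$ be the convergents of $\alpha$,
let $\|y\|$ be the distance from a real number $y$ to $\Z$, and put
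\[
\beta=\beta(\alpha)=\limsup_{k\to\infty}\frac{\ln q_{k+1}}{q_k},\qquad
\delta=\delta(\alpha,\theta)=\limsup_{|n|\to\infty}\frac{-\ln\|2\theta+n\alpha\|}{|n|}.
\]
Avila, You and Zhou \cite{AYZ} proved that the spectrum is purely singular
continuous for all $\theta$ if $\ln\lambda<\beta$, and that Anderson
localization (pure point spectrum with exponentially decaying eigenfunctions)
holds for a.e.\ $\theta$ if $\ln\lambda>\beta$. We replace these two conditions
by a single necessary and sufficient one, which applies to individual phases.

Suppose $2\theta\notin\alpha\Z+\Z$. Put $x_j=2\cos2\pi(\theta+j\alpha)$, so that
$|x_0-x_j|=4|\sin\pi j\alpha\,\sin\pi(2\theta+j\alpha)|\ne0$ for $j\neq0$, and define
\begin{equation}\label{deff}
f(0)=1,\qquad f(\pm n)=\prod_{j=1}^n\frac1{\lambda(x_0-x_{\pm j})}\quad(n\ge1).
\end{equation}

\begin{Theorem}\label{main}
Let $\alpha\in\R\setminus\Q$, $\lambda>1$ and $2\theta\notin\alpha\Z+\Z$.
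\begin{enumerate}
\item If $\sum_{n\in\Z}f(n)^2=\infty$, the spectrum of
$H_{\lambda,\alpha,\theta}$ is purely singular continuous.
\item If $\sum_{n\in\Z}f(n)^2<\infty$, the spectrum of
$H_{\lambda,\alpha,\theta}$ is pure point, and every eigenfunction $u$ satisfies
\begin{equation}\label{rate}
\limsup_{|n|\to\infty}\frac{\ln|u(n)|}{|n|}=\limsup_{|n|\to\infty}\frac{\ln|f(n)|}{|n|}.
\end{equation}
\end{enumerate}
\end{Theorem}

Thus mixed spectrum does not occur at these phases. The root test gives the
transition point. Define the arithmetic quantity
\[
\gamma=\gamma(\alpha,\theta)=\max_{\pm}\ \limsup_{n\to\infty}\
-\frac1n\sum_{j=1}^n\ln\big|4\sin\pi j\alpha\,\sin\pi(2\theta\pm j\alpha)\big|.
\]

\begin{Corollary}\label{threshold}
Let $2\theta\notin\alpha\Z+\Z$. The spectrum is purely singular continuous if
$0<\ln\lambda<\gamma$. Anderson localization holds if $\ln\lambda>\gamma$, and
then both sides of \eqref{rate} equal $\gamma-\ln\lambda$.
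\end{Corollary}

For typical phases the criterion becomes a condition on the continued fraction.
It covers the line $\lambda=e^\beta$, which was left open in \cite{AYZ}.

\begin{Theorem}\label{ae}
Let $\alpha\in\R\setminus\Q$ and $\lambda>1$. If
\[
\sum_{k}\frac{q_{k+1}}{q_k\lambda^{q_k}}<\infty,
\]
then $H_{\lambda,\alpha,\theta}$ has pure point spectrum for a.e.\ $\theta$.
Otherwise it has purely singular continuous spectrum for a.e.\ $\theta$.
\end{Theorem}

We also find the optimal upper bound for $\gamma$ in terms of $\beta$ and $\delta$. Let
\[
\Gamma(\beta,\delta)=\min\big\{\delta+2\beta,\ \max\{2\delta,\beta+\tfrac\delta2\}\big\}
=\begin{cases}\beta+\delta/2,&\delta\le2\beta/3,\\
2\delta,&2\beta/3\le\delta\le2\beta,\\ \delta+2\beta,&\delta\ge2\beta.\end{cases}
\]

\begin{Theorem}\label{bounds}
If $2\theta\notin\alpha\Z+\Z$, then
$\max\{\beta,\delta\}\le\gamma\le\Gamma(\beta,\delta)$. For every $\alpha$ with
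$0<\beta<\infty$ and every $0<d<\infty$, there is such a $\theta$ with
$\delta(\alpha,\theta)=d$ and $\gamma(\alpha,\theta)=\Gamma(\beta,d)$.
\end{Theorem}

\begin{Remark}
Consequently $\ln\lambda>\beta+\delta$ implies localization when
$\delta\le\beta$. For each $\alpha$ with $0<\beta<\infty$ and each finite value
$\delta>\beta$, there are phases for which it does not.
\end{Remark}

\begin{Remark}
Our proof does not cover the countably many completely resonant phases,
$2\theta\in\alpha\Z+\Z$. For these, Liu proved localization for
$\ln\lambda>2\beta$ \cite{L25} and singular continuity for
$0<\ln\lambda<2\beta$ \cite{L26}. With the known results for $\lambda\le1$, the
only case whose spectral type remains undecided is therefore
$2\theta\in\alpha\Z+\Z$ with $\lambda=e^{2\beta}>1$.
\end{Remark}

We now describe earlier work. The spectrum is purely absolutely continuous for
$\lambda<1$ \cite{Av} and purely singular continuous for $\lambda=1$ \cite{J21}.
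For $\lambda>1$, Aubry and Andr\'e \cite{AA} predicted point spectrum, and
Jitomirskaya \cite{J99} proved it for Diophantine frequencies and phases. There
are two obstructions: frequency resonances \cite{AS}, measured by $\beta$, and
phase resonances \cite{JS}, measured by $\delta$. Each is understood in the
absence of the other. After \cite{AJ,AYZ}, Jitomirskaya and Liu showed that the
transition is at $\ln\lambda=\beta$ when $\delta=0$ \cite{JL18}, and at
$\ln\lambda=\delta$ when $\beta=0$ \cite{JL24}.

When both are present, the sum $\beta+\delta$ was the conjectured transition
point; see \cite{J95} and the discussion in \cite{L24,L25}. It is the correct
one for completely resonant phases. However, Liu \cite{L24} constructed pairs
$(\alpha,\theta)$ with a smaller threshold, and He and Wang \cite{HW} obtained
pairs with any prescribed $\beta,\delta\in(0,\infty)$ and threshold
$\max\{\beta,\delta\}$. So the lower bound in Theorem \ref{bounds} is also
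attained. On the line $\lambda=e^\beta$, Avila, Jitomirskaya and Zhou \cite{AJZ}
showed that each of the two spectral types occurs for a dense set of
frequencies. To our knowledge, no formula for the threshold of a general pair,
and no criterion on the transition line, was known.

The proof of Theorem \ref{main} uses no Green's function estimates and no KAM
scheme. We compare the Aubry dual cocycle with a one-sided cocycle whose Floquet
solutions have Taylor coefficients $f(\pm n)$. Either cocycle, if it is
$L^2$-conjugate to a constant, can be turned into a polynomial $\SU$ cocycle,
and we prove that the new conjugacy has vanishing mean oscillation. Wiener--Hopf
factorization then produces $f\in\ell^2$ from one eigenfunction. In the other
direction, $f\in\ell^2$ yields an injective compact operator commuting with
$H_{\lambda,\alpha,\theta}$.

Conjugacies of class $L^2$ were used in this subject in \cite{AK,JK,AJM}. The
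factorizations and subspaces below are standard in the theory of loop groups
\cite{PS}. A Riemann--Hilbert approach to related $q$-difference systems appears
in \cite{Ga}, and Hankel operators built from almost Mathieu eigenfunctions
appear in \cite{BM}.

\section{Preliminaries}

\subsection{Continued fractions}
We write $p=p_k$, $q=q_k$, $q'=q_{k+1}$ and $\eta=q\alpha-p$. Then
\[
\frac1{2q'}<|\eta|<\frac1{q'},\qquad \|j\alpha\|\ge|\eta|\quad(0<|j|<q').
\]
Any $q$ consecutive points of an orbit of the rotation by $\alpha$ are
$\frac1{2q}$-separated and $\frac2q$-dense.

\subsection{Hardy spaces and factorization}
We identify $x\in\T=\R/\Z$ with $z=e^{2\pi ix}$. Let $H^p_+$ and $H^p_-$ be the
Hardy spaces of $|z|<1$ and of $1<|z|\le\infty$, with scalar, vector or matrix
values. Both contain the constants. Let $P_-$ be the orthogonal projection of
$L^2$ onto $H^2_-$. For an interval $I$ put
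\[
\Omega(F,I)=\frac1{|I|^2}\int_I\int_I\|F(x)-F(y)\|\,dx\,dy .
\]
We say that $F\in\mathrm{VMO}$ if $\Omega(F,I)\to0$ uniformly as $|I|\to0$.
We use two classical results.

\begin{Theorem}[Wiener--Masani \cite{WM}]\label{wm}
If $W\in L^1$ is a positive definite matrix function and $\ln\det W\in L^1$,
then $W=GG^*$, where $G\in H^2_-$ and $\det G$ is outer.
\end{Theorem}

\begin{Theorem}\label{wh}
Let $U:\T\to\SU$ belong to $\mathrm{VMO}$.
\begin{enumerate}
\item The commutator of $P_-$ with multiplication by $U$ is compact on $L^2$.
\item $U=G_1D\Psi$, where $G_1^{\pm1}\in H^2_-$, $\Psi^{\pm1}\in H^2_+$, the
determinants of $G_1$ and $\Psi$ are constant, and $D=\diag(z^\kappa,z^{-\kappa})$
for an integer $\kappa\ge0$.
\end{enumerate}
\end{Theorem}

Part (1) is the Hartman--Sarason theorem \cite{Pe}. It implies that the Toeplitz
operator with symbol $U$ is Fredholm. Simonenko's theorem \cite{BS,CG} then
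gives the factorization, with $D=\diag(z^{\kappa_1},z^{\kappa_2})$. Since
$\det U=1$, and $\det G_1^{\pm1}\in H^1_-$, $\det\Psi^{\pm1}\in H^1_+$, we have
$\kappa_1+\kappa_2=0$ and both determinants are constant.

\subsection{Aubry duality and the one-sided cocycle}
From now on $2\theta\notin\alpha\Z+\Z$ and $H=H_{\lambda,\alpha,\theta}$. Put
$\omega=e^{2\pi i\alpha}$, $t=e^{2\pi i\theta}$, $R=\diag(t,t^{-1})$. On row
vectors $v\in L^2(\T,\C^2)$ define
\[
(Tv)(z)=v(\omega z)R,\qquad \cL=z+z^{-1}+\lambda(T+T^{-1}).
\]
With $\hat u(z)=\sum u(n)z^n$, the unitary map
$(u_1,u_2)\mapsto(\hat u_1(z),\hat u_2(1/z))$ transforms $H\oplus H$ into
$\cL=\cL_1\oplus\cL_2$. Consider the cocycles
\[
S_E(z)=\begin{pmatrix}(E-z-z^{-1})/\lambda&-1\\1&0\end{pmatrix},\qquad
S_*(z)=\begin{pmatrix}x_0-z/\lambda&-1\\1&0\end{pmatrix}.
\]
Let $[v]$ be the matrix with rows $v$ and $T^{-1}v$. If $S$ is one of these
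cocycles, a matrix function $M$ satisfies
\begin{equation}\label{conj}
M(\omega z)R=S(z)M(z)
\end{equation}
if and only if $M=[v]$ with $Tv+T^{-1}v=S_{11}v$. In that case $\det M$ is
invariant under the rotation, hence constant.

\begin{Lemma}\label{sol}
\begin{enumerate}
\item If $0\ne u\in\ell^2$ and $Hu=Eu$, then $B=[(\hat u(z),\hat u(1/z))]$
satisfies \eqref{conj} with $S=S_E$, and $\det B\neq0$.
\item Let $F_\pm(z)=\sum_{n\ge0}f(\pm n)z^n$ and $\Phi=[(F_+,F_-)]$. The power
series solutions of \eqref{conj} with $S=S_*$ are the matrices $\Phi C$, with
$C$ constant and diagonal. Also $\det\Phi=t-t^{-1}\ne0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The equation is $\cL v=Ev$. The columns $b_+,b_-$ of $B$ are nonzero a.e.,
by ergodicity. If $\det B=0$, then $b_-=gb_+$ for a measurable scalar $g\neq0$,
and \eqref{conj} gives $g(\omega z)=t^2g(z)$. So $t^2$ is an eigenvalue of the
rotation, that is, $2\theta\in\alpha\Z+\Z$, which we excluded.

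(2) The Taylor coefficients $c_n$ of the two components of $v$ must satisfy
$\lambda(x_0-x_{\pm n})c_n=c_{n-1}$ for $n\ge1$, with $c_0$ free. This is
\eqref{deff}. The determinant is found by setting $z=0$.
\end{proof}

\section{Unitary cocycles}

The following regularity statement is used for both parts of Theorem
\ref{main}. It needs no arithmetic assumption.

\begin{Proposition}\label{vmo}
Let $A:\T\to\SU$ be a trigonometric polynomial of degree at most one, and let
$R\in\SU$. If $U:\T\to\SU$ is measurable and $U(x+\alpha)R=A(x)U(x)$ a.e., then
$U\in\mathrm{VMO}$.
\end{Proposition}

\begin{proof}
The iterate
\[
A_m(x)=A(x+(m-1)\alpha)\cdots A(x)=U(x+m\alpha)R^mU(x)^{-1}
\]
has degree at most $m$. Since all the matrices are unitary,
\begin{equation}\label{move}
|\Omega(U,I+m\alpha)-\Omega(U,I)|\le\Omega(A_m,I)\le\Omega(U,I)+\Omega(U,I+m\alpha).
\end{equation}

\emph{Step 1: $\|A_m'\|_\infty=o(m)$.}
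The family $\{A_m\}$ is precompact in $L^2$, because translation is continuous
in $L^2$ and $\SU$ is compact. Its Fourier tails are therefore uniformly small,
and the bound on the degree gives $\|A_m'\|_{L^2}=o(m)$. Given $\varepsilon>0$,
fix $n$ with $\int\|A_n'\|\le\varepsilon n$. We have
$\|A_{\ell n}'(x)\|\le\sum_{i<\ell}\|A_n'(x+in\alpha)\|$. By unique ergodicity
this is at most $2\varepsilon\ell n$ for all $x$ when $\ell$ is large. The claim follows.

\emph{Step 2: intervals of length $1/q$.}
If $|I|\ge1/q$, the intervals $I+m\alpha$, $0\le m<q$, cover each point at most
$3q|I|$ times. Approximating $U$ in $L^1$ by a continuous function and averaging
over $m$, we get
\begin{equation}\label{good}
\min_{0\le m<q}\Omega(U,I+m\alpha)\to0\quad\text{uniformly as $|I|\to0$ with $|I|\ge1/q$}.
\end{equation}
Below, $o(1)$ refers to $q=q_k\to\infty$. By Step 1, \eqref{move} and
\eqref{good}, $\Omega(U,I)=o(1)$ uniformly over intervals of length $1/q$. Using
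\eqref{move} again, for each fixed $0<c\le1$,
\begin{equation}\label{mean}
\Omega(A_m,I)=o(1)\quad\text{uniformly in $m\ge0$ and $c/q\le|I|\le1/q$}.
\end{equation}
Put $\osc F=\sup_{|x-y|\le1/q}\|F(x)-F(y)\|$. It follows from \eqref{mean} that
\begin{equation}\label{lip}
\|A_m'\|_\infty=O(q)\quad\Longrightarrow\quad\osc A_m=o(1).
\end{equation}

Let $h=q|\eta|$. We will prove
\begin{equation}\label{claim}
\max_{0\le\ell\le1/h}\osc A_{\ell q}=o(1).
\end{equation}
With Step 1 this gives $\osc A_m=o(1)$ for all $m<q'$. Then \eqref{move}, and
\eqref{good} with $q'$ in place of $q$, give $\Omega(U,I)=o(1)$ for
$1/q'\le|I|\le1/q$. This is the proposition. In proving \eqref{claim} we may
pass to subsequences.

\emph{Step 3: the $q$-th iterate.}
Let $Y=\pm A_q$, with the sign chosen to minimize $\mu=\|Y-\mathrm{Id}\|_\infty$. Then
\[
A_{\ell q}(x)=\pm Y(x+(\ell-1)\eta)\cdots Y(x).
\]
Bernstein's inequality gives $\|Y'\|_\infty\le2\pi q\mu$ and
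$\|Y''\|_\infty\le(2\pi q)^2\mu$. If $\mu=O(h)$, then
$\|A_{\ell q}'\|_\infty=O(q)$ for $\ell\le1/h$, and \eqref{lip} proves
\eqref{claim}. So assume $h=o(\mu)$.

Write $Y=e^{\rho\nu}=\cos\rho+\nu\sin\rho$, with $\rho(x)\in[0,\pi]$ and
$\nu(x)\in\mathfrak{su}(2)$ of norm one. Thus $\rho$ is the angular distance
from $Y$ to the identity, and $\|Y-\mathrm{Id}\|=2\sin(\rho/2)$. We first show that
\begin{equation}\label{slow}
\|Y'\|_\infty=o(q\mu).
\end{equation}
If $\mu$ is bounded below, this is Step 1. If $\mu\to0$, take
$\ell=\lfloor1/(2\mu)\rfloor$. Then $\osc A_{\ell q}=o(1)$ by \eqref{lip}, and
$A_{\ell q}$ differs from $\pm Y^\ell$ by $O(\ell^2|\eta|q\mu)=O(h/\mu)=o(1)$.
Now $Y^\ell=e^{\ell\rho\nu}$ with $\ell\rho\le\pi/4$, and the exponential map is
bi-Lipschitz on this ball. Hence $\osc Y=o(\mu)$. Together with the bound on
$Y''$, this gives \eqref{slow}.

For $0\le j<q$ we have $Y(x+j\alpha)=A_j(x+\eta)Y(x)A_j(x)^{-1}$, so
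$\rho(x+j\alpha)=\rho(x)+O(h)$. The points $j\alpha$ are $2/q$-dense, so by
\eqref{slow} $\rho$ is constant on $\T$ up to $o(\mu)$. The choice of sign gives
$\rho\le\pi/2+o(1)$. Hence, for large $q$,
\[
\mu/2\le\sin\rho\le\mu,\qquad
\Delta:=\|\rho'\|_\infty=o(q\mu),\qquad \|\nu'\|_\infty=o(q).
\]
Fix $x$. For $|y-x|\le2/q$ we can write $\nu(y)=V(y)\nu(x)V(y)^{-1}$, with
$V(y)\in\SU$, $V(x)=\mathrm{Id}$ and $\|V'\|=o(q)$. Then
$V(y+\eta)^{-1}V(y)=\mathrm{Id}+o(h)$. Therefore, for $|y-x|\le1/q$ and $\ell\le1/h$,
\begin{equation}\label{adiab}
A_{\ell q}(y)=\pm e^{\varphi_\ell(y)\nu(x)}+o(1),\qquad
\varphi_\ell(y)=\sum_{i<\ell}\rho(y+i\eta).
\end{equation}
So \eqref{claim} follows if $\Delta=o(qh)$.

\emph{Step 4: $\Delta=o(qh)$.}
The function $\tau=\cos\rho=\frac12\tr Y$ is a trigonometric polynomial of degree
at most $q$, and $\|\tau'\|_\infty\le\mu\Delta$. So
$\|\tau''\|_\infty\le2\pi q\mu\Delta$. From
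$\tau''=-\rho''\sin\rho-(\rho')^2\cos\rho$ we get $\|\rho''\|_\infty\le13q\Delta$
for large $q$. Choose $x$ with $|\rho'(x)|=\Delta$. Within distance $1/(30q)$ of
$x$, the derivative $\rho'$ keeps its sign and $|\rho'|\ge\Delta/2$.

Suppose $\Delta\ge\varepsilon qh$ along a subsequence, where $0<\varepsilon\le1$.
Put $c=\varepsilon/100$ and $\ell=\lfloor cq/\Delta\rfloor$. Then $\ell\to\infty$
and $\ell|\eta|\le1/(100q)$. On the interval $I$ of length $1/(30q)$ centered at
$x$, the derivative $\varphi_\ell'$ keeps its sign and
$cq/3\le|\varphi_\ell'|\le cq$. By \eqref{adiab}, $\Omega(A_{\ell q},I)$ stays
bounded away from zero. This contradicts \eqref{mean}.
\end{proof}

\begin{Lemma}\label{unitary}
Let $S$ be $S_E$ or $S_*$, and let $M\in L^2$ solve \eqref{conj} with
$\det M\ne0$. Then $M=GU$, where $G^{\pm1}\in H^2_-$ and $U:\T\to\SU$ belongs to
$\mathrm{VMO}$.
\end{Lemma}

\begin{proof}
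Apply Theorem \ref{wm} to $MM^*$. The outer function $\det G$ has constant
modulus, so it is constant, and we can normalize $\det G=\det M$. Then
$G^{-1}\in H^2_-$, and $U=G^{-1}M$ takes values in $\SU$. Moreover
\begin{equation}\label{defA}
A(z):=U(\omega z)RU(z)^{-1}=G(\omega z)^{-1}S(z)G(z)\in zH^1_-.
\end{equation}
The complex conjugate of each entry of an $\SU$ matrix is, up to sign, another
entry. So $A$ has no Fourier modes below $-1$ either, and Proposition \ref{vmo} applies.
\end{proof}

\section{Singular continuous spectrum}

For $\lambda>1$ the Lyapunov exponent is positive \cite{He}, so there is no
absolutely continuous spectrum for any $\theta$ \cite{LS}. Theorem
\ref{main}(1) and formula \eqref{rate} therefore follow from the next result.

\begin{Theorem}\label{necessary}
If $H$ has an eigenfunction $u\in\ell^2$, then $f\in\ell^2$. For each $s>0$, we
have $u(n)=O(e^{-s|n|})$ if and only if $f(n)=O(e^{-s|n|})$.
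\end{Theorem}

\begin{proof}
Take $B$ from Lemma \ref{sol}. By Lemma \ref{unitary} and Theorem \ref{wh},
$B=GU=GG_1D\Psi$. With $A$ as in \eqref{defA}, put
\[
Z(z)=\Psi(\omega z)R\Psi(z)^{-1},\qquad
\widetilde A(z)=G_1(\omega z)^{-1}A(z)G_1(z)=D(\omega z)Z(z)D(z)^{-1}.
\]
Then $Z\in H^1_+$, $\det Z=1$ and $\widetilde A\in zH^1_-$. Evaluating at
infinity, we see that the coefficient of $z$ in $\widetilde A$ is conjugate to
the coefficient of $z$ in $S_E$, which is $\diag(-1/\lambda,0)$.

The diagonal entries of $\widetilde A$ are $\omega^{\kappa}Z_{11}$ and
$\omega^{-\kappa}Z_{22}$. They lie in $H^1_+\cap zH^1_-$, so they are
polynomials. Suppose $\kappa\ge1$. Then
$\widetilde A_{12}=\omega^\kappa z^{2\kappa}Z_{12}\in z^2H^1_+\cap zH^1_-=\{0\}$.
So $Z_{11}Z_{22}=1$, and both polynomials are constant. But the coefficient of
$z$ in $\tr\widetilde A$ is $-1/\lambda$. This contradiction shows that $\kappa=0$.

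Hence $Z=\widetilde A$ is a polynomial of degree one. Moving a constant matrix
from $\Psi$ to $G_1$, we may assume
\[
Z(z)=Z(0)+z\diag(-1/\lambda,0).
\]
Since $\det Z\equiv1$, the lower right entry of $Z(0)$ vanishes. Since
$Z(0)=\Psi(0)R\Psi(0)^{-1}$, its trace is $x_0$. After a further conjugation by a
constant diagonal matrix, we have $Z=S_*$.

By Lemma \ref{sol}(2), $\Psi=\Phi C$ with $C$ diagonal, and $C$ is invertible
because $\Psi(0)$ is. Thus $\Phi\in H^2_+$, which means $f\in\ell^2$.

Finally, $B=N\Phi C$ and $\Phi C=N^{-1}B$, where $N=GG_1$. The Fourier
coefficients of $N^{\pm1}\in H^1_-$ are bounded and vanish at positive indices.
So the $n$-th coefficient of $B$ is $O(e^{-sn})$ as $n\to+\infty$ if and only if
that of $\Phi$ is. The first rows of these coefficients are $(u(n),u(-n))$ and
$(f(n),f(-n))$, and the second rows have the same size.
\end{proof}

\section{Pure point spectrum}

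It remains to prove the following part of Theorem \ref{main}(2).

\begin{Theorem}\label{sufficient}
If $\lambda>1$ and $f\in\ell^2$, then $H$ has pure point spectrum.
\end{Theorem}

Here $\Phi\in H^2_+$, and also $\Phi^{-1}\in H^2_+$ since $\det\Phi$ is constant.
Write $\Phi=GU$ as in Lemma \ref{unitary}. Consider the closed subspace
\[
\cW=\big\{v\in L^2(\T,\C^2):\ v=(a,b)\Phi\ \text{ with }a\in H^1_-,\ b\in z^{-1}H^1_-\big\}.
\]
Since $G^{\pm1}\in H^2_-$, and since $H^{2/3}_-\cap L^2=H^2_-$ by Smirnov's theorem,
\begin{equation}\label{sandwich}
z^{-1}H^2_-U\subset\cW\subset H^2_-U .
\end{equation}

\begin{Lemma}\label{inv}
$\cL\cW\subset\cW$.
\end{Lemma}

\begin{proof}
Let $v=(a,b)\Phi\in\cW$. From $\Phi(\omega z)R=S_*(z)\Phi(z)$ we find
$\cL v=(\tilde a,\tilde b)\Phi$, where
\begin{align*}
\tilde a(z)&=(z+z^{-1})a(z)+(\lambda x_0-z)a(\omega z)+\lambda\big(b(\omega z)-b(z/\omega)\big),\\
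\tilde b(z)&=(z+z^{-1})b(z)+(\lambda x_0-z/\omega)b(z/\omega)+\lambda\big(a(z/\omega)-a(\omega z)\big).
\end{align*}
Write $a=a_0+O(z^{-1})$ and $b=b_{-1}z^{-1}+O(z^{-2})$ at infinity. The
coefficient of $z$ in $\tilde a$ is $a_0-a_0=0$. The constant term of $\tilde b$
is $b_{-1}-b_{-1}+\lambda(a_0-a_0)=0$. So $\tilde a\in H^1_-$ and
$\tilde b\in z^{-1}H^1_-$.
\end{proof}

\begin{Lemma}\label{nondeg}
If one component of $v\in H^2_-U$ vanishes identically, then $v=0$.
\end{Lemma}

\begin{proof}
Suppose $v\neq0$. The nonzero row $(a,b)=v\Phi^{-1}\in H^1_-$ annihilates a
column of $\Phi$. Both entries of that column are nonzero a.e., so their ratio
equals $m=-b/a$ a.e.\ on the circle. The function $m$ is meromorphic and of
bounded type in $1<|z|\le\infty$. By \eqref{conj},
\begin{equation}\label{riccati}
m(\omega z)=x_0-\frac z\lambda-\frac1{m(z)}
\end{equation}
on the circle, and hence throughout $|z|>1$.

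By \eqref{riccati}, $m$ has a zero at a finite point $z$ exactly when it has a
pole of the same order at $\omega z$. By Jensen's formula,
$J(r)=\int\ln|m(re^{2\pi ix})|\,dx$ is an affine function of $\ln r$ for $r>1$.
At infinity, \eqref{riccati} forces either $|m(z)|\sim|z|/\lambda$ or
$|m(z)|\sim\lambda/|z|$. Therefore $|J(r)|=|\ln(r/\lambda)|$ for all $r>1$.

We have $S_*(z)(m(z),1)^{\mathsf T}=m(z)(m(\omega z),1)^{\mathsf T}$. So on a circle
$|z|=r$ free of zeros and poles of $m$, the cocycle $S_*$ is continuously
conjugate to a triangular one with diagonal $(m,1/m)$. Its Lyapunov exponent on
that circle is $|J(r)|$, which is strictly decreasing for $1<r<\lambda$. But
$S_*$ is entire, so this exponent is nondecreasing in $r$ by subharmonicity.
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sufficient}]
Let $Q$ be the orthogonal projection onto $\cW$. By Lemma \ref{inv} it commutes
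with the self-adjoint operator $\cL$. By \eqref{sandwich} it differs by a finite
rank operator from the projection $v\mapsto(P_-(vU^{-1}))U$ onto $H^2_-U$. By
Theorem \ref{wh}(1), $Q-P_-$ is compact.

Let $Kg$ be the first component of $Q(0,g)$. Since $P_-$ acts componentwise, $K$
is compact. Also $\cL_1K=K\cL_2$.

We claim that $K$ is injective. If $Kg=0$, then $Q(0,g)=0$ by Lemma
\ref{nondeg}. So $(0,g)\perp z^{-1}H^2_-U$, which means $(0,g)=(n_1,n_2)U$ with
$n_1,n_2\in H^2_+$. The map $(v_1,v_2)\mapsto(-\bar v_2,\bar v_1)$ commutes with
right multiplication by $\SU$ matrices. Hence
\[
(-\bar g,0)=(-\bar n_2,\bar n_1)U\in H^2_-U,
\]
and $g=0$ by Lemma \ref{nondeg}.

Thus $K^*K$ is compact, injective and self-adjoint, and it commutes with
$\cL_2$. Its eigenspaces are finite dimensional, invariant under $\cL_2$, and
span $L^2$. So $\cL_2$, which is unitarily equivalent to $H$, has an orthonormal
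basis of eigenvectors.
\end{proof}

\section{The transition point}

\subsection{Products of sines}
Put $\Lambda_n(y)=-\sum_{j=1}^n\ln|2\sin\pi(y+j\alpha)|$, so that
\[
\ln|\lambda^nf(\pm n)|=\Lambda_n(0)+\Lambda_n(\pm2\theta).
\]
Given $n$, choose $k$ with $q\le n<q'$, and put
\[
\ell=\lfloor n/q\rfloor,\qquad b(n)=-\frac{\ln(\ell|\eta|)}q>0,\qquad
\cE(y)=\Big\{1\le j\le n:\|y+j\alpha\|<\frac1{4q}\Big\}.
\]
Distinct elements of $\cE(y)$ differ by at least $q$. The first lemma is a
variant of the product estimate in \cite[Section 9]{AJ}.

\begin{Lemma}\label{product}
Uniformly in $y$,
$\Lambda_n(y)=-\sum_{j\in\cE(y)}\ln\|y+j\alpha\|+o(n)$.
\end{Lemma}

\begin{proof}
Fix a small $s>0$ and let $g_s(y)=\ln\max\{|2\sin\pi y|,s\}$. Its Birkhoff sums
equal $n\int g_s+o(n)$ uniformly, and $\int g_s\to0$ as $s\to0$. We have
\[
0\le g_s(y)-\ln|2\sin\pi y|\le\ln^+(s/\|y\|).
\]
In a block of at most $q$ consecutive indices, those outside $\cE(y)$ contribute
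at most $2\sum_{i\ge1}\ln^+(4qs/i)\le8qs$ to this difference, by separation.
There are at most $2n/q$ blocks. Each $j\in\cE(y)$ contributes
$-\ln\|y+j\alpha\|+O_s(1)$, and $\#\cE(y)=o(n)$. Now let $s\to0$.
\end{proof}

\begin{Lemma}\label{upper}
If $\delta<\infty$, then $\frac1n\ln|\lambda^nf(\pm n)|\le\Gamma(b(n),\delta)+o(1)$.
\end{Lemma}

\begin{proof}
Write $b=b(n)$ and $y=\pm2\theta$. The points $j\alpha$, $0\le j\le n$, are
$|\eta|$-separated, and $\#\cE(0)\le\ell$. So
\[
\Lambda_n(0)\le\sum_{i=1}^{\ell}\ln\frac2{i|\eta|}+o(n)=b\ell q+o(n).
\]
Next, $\#\cE(y)\le\ell+1$. The largest term of the sum over $\cE(y)$ is at most
$\delta n+o(n)$. By separation, the other terms total at most $b\ell q+o(n)$.
This proves the bound $\delta+2b$.

Fix $\varepsilon>0$. If $b\le\delta/2+\varepsilon$, that bound is at most
$2\delta+2\varepsilon$. Suppose $b>\delta/2+\varepsilon$. Every $j\le n$ is
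congruent mod $q$ to some $j'$ with $|j'|\le q/2$, and for large $n$,
\[
\|y+j\alpha\|\ge\|y+j'\alpha\|-(\ell+1)|\eta|
\ge e^{-(\delta+\varepsilon)q/2}-2e^{-bq}\ge e^{-(\delta/2+\varepsilon)q}.
\]
If $\#\cE(y)=\ell+1$, then the smallest element of $\cE(y)$ is at most $n-\ell q$,
and it contributes at most $\delta(n-\ell q)+o(n)$. So in either case
\[
\Lambda_n(0)+\Lambda_n(y)\le(b+\delta/2+\varepsilon)\ell q+\delta(n-\ell q)+o(n).
\]
This proves the bound $\max\{2\delta,b+\delta/2\}$.
\end{proof}

\subsection{Proof of Theorem \ref{ae}}
Put $L=\ln\lambda$, $\xi_k=q_{k+1}/(q_k\lambda^{q_k})$ and
$\cN=\{k:q_{k+1}\ge\lambda^{q_k/2}\}$. Almost every $\theta$ satisfies
$\|2\theta+j\alpha\|\ge c(\theta)(1+|j|)^{-2}$ for all $j$, with $c(\theta)>0$. We
consider only such $\theta$, so $\delta=0$.

Let $k\in\cN$ and $n=\ell q+r\le\lambda^{q/5}$, with $0\le r<q$. In the product
defining $f(\pm n)$, replace $\alpha$ by $p/q$ in all the factors
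$\sin\pi(2\theta\pm j\alpha)$, and in the factors $\sin\pi j\alpha$ with $q\nmid j$.
The new factors have modulus at least $c'q^{-2}$. So the total relative error is
$O(n^2q^2|\eta|)=o(1)$. For $j=iq$, replace $|2\sin\pi j\alpha|$ by $2\pi i|\eta|$,
at the same cost. Since
\[
\prod_{j=1}^{q-1}\Big|2\sin\frac{\pi jp}q\Big|=q,\qquad
\prod_{j=1}^{q}\Big|2\sin\pi\Big(2\theta\pm\frac{jp}q\Big)\Big|=2|\sin2\pi q\theta|,
\]
we obtain, uniformly in these $n$,
\begin{equation}\label{block}
|f(\pm n)|=(1+o(1))\frac{X_k^\ell}{\ell!}|f(\pm r)|,\qquad
X_k=\frac{\lambda^{-q}}{4\pi q|\eta|\,|\sin2\pi q\theta|}\asymp\frac{\xi_k}{\|2q_k\theta\|}.
\end{equation}

Suppose $\sum\xi_k<\infty$, so that $\beta\le L$. If $q\le n<q'$ and either
$k\notin\cN$ or $n>\lambda^{q/5}$, then $b(n)\le4L/5+o(1)$. For large such $n$,
Lemma \ref{upper} gives $|f(\pm n)|\le e^{-Ln/10}$. Since
$\int\min\{1,X_k^2\}\,d\theta\le C\xi_k$, we have $\sum X_k^2<\infty$ for a.e.\
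$\theta$. By \eqref{block}, the sums $s_k=\sum_{|n|<q_k}f(n)^2$ satisfy
\[
s_{k+1}\le(1+CX_k^2)s_k+2\sum_{q_k\le n<q_{k+1}}e^{-Ln/5}
\]
for large $k$. So they are bounded, and $f\in\ell^2$.

Suppose $\sum\xi_k=\infty$. Since $\sum1/q_k<\infty$, the series still diverges
over the indices with $\xi_k\ge1/q_k$. These indices satisfy
$q_{k+1}\ge\lambda^{q_k}$, so they belong to $\cN$. For them put
\[
\Theta_k=\{\theta\in\T:\|2q_k\theta\|\le\min\{\xi_k,1/4\}\}.
\]
Then $\sum|\Theta_k|=\infty$. The set $\Theta_k$ consists of intervals of length
at least $1/(4q_k^2)$. For $k'>k$, the set $\Theta_{k'}$ is periodic with period
at most $\lambda^{-q_k}$. Thus
\[
|\Theta_k\cap\Theta_{k'}|\le(1+4q_k^2\lambda^{-q_k})|\Theta_k||\Theta_{k'}|.
\]
By the second moment form of the Borel--Cantelli lemma, a.e.\ $\theta$ lies in
infinitely many $\Theta_k$. Along these $k$, \eqref{block} shows that $|f(q_k)|$
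is bounded below, so $f\notin\ell^2$. In both cases Theorem \ref{main} concludes
the proof. \qed

\subsection{Proof of Theorem \ref{bounds}}
All terms of the sum in Lemma \ref{product} are positive. Keeping only the term
$j=n$ gives $\gamma\ge\max\{\beta,\delta\}$. The upper bound follows from Lemma
\ref{upper}, since $\limsup b(n)\le\beta$.

Now fix $0<\beta<\infty$ and $d>0$. We construct nested closed intervals $I_i$ of
length $e^{-dN_i}$, and take $2\theta$ in their intersection. Start with a large
$N_0$ and an interval $I_0$ avoiding the points $-n\alpha$, $|n|\le2N_0$.

Given $I_{i-1}$ and $M=N_{i-1}$, choose $q$ very large, from a subsequence along
which $\ln q'/q\to\beta$. Below, $o(1)$ refers to $i\to\infty$. Choose an integer
$r\in[q/2-q/M,q/2]$ such that $-r\alpha$ lies in the middle third of $I_{i-1}$ and
\begin{equation}\label{avoid}
\|(n-r)\alpha\|\ge2e^{-d|n|}\qquad\text{for }2M<|n|\le\tfrac2d\ln q.
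\end{equation}
This is possible. By unique ergodicity, at least $qe^{-dM}/(4M)$ values of $r$
satisfy the first condition. By separation, at most $C_dqe^{-2dM}+O(\ln q)$
values violate \eqref{avoid}.

Put $b=\min\{\beta,d/2\}$. Let $\ell=\lceil qe^{(\beta-b)q}\rceil$ if
$d\ge2\beta/3$, and $\ell=0$ otherwise. Define
\[
N_i=N=r+\ell q,\qquad I_i=-N\alpha+[e^{-dN},2e^{-dN}].
\]
Every $y\in I_i$ is within $e^{-cq}$ of $-r\alpha$, for a fixed $c>0$. In
particular $I_i\subset I_{i-1}$. We claim that for $y\in I_i$,
\begin{equation}\label{dd}
\|y+n\alpha\|\ge e^{-(d+o(1))|n|}\qquad\text{for }2M<|n|\le2N.
\end{equation}
If $n\not\equiv r\pmod q$, this follows from \eqref{avoid} when
$|n|\le\frac2d\ln q$, and from $\|y+n\alpha\|\ge1/(4q)$ otherwise. For $n=N$ it
is clear. The remaining $n$ satisfy $|n|\ge r=(\frac12-o(1))q$, and we treat them
in two cases.

\emph{Case $d\ge2\beta/3$.} Here $\ell|\eta|=e^{-(b+o(1))q}$ and
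$e^{-dN}=o(|\eta|)$. So $\|y+n\alpha\|\asymp|n-N||\eta|/q$. For $|n|\le N/2$ this
is $e^{-(b+o(1))q}$, and $bq\le(d+o(1))|n|$. For $|n|>N/2$ it is $e^{-o(|n|)}$.
This proves \eqref{dd}. In Lemma \ref{product}, keep the indices
$q,2q,\dots,\ell q$ for $\Lambda_N(0)$, and $r,r+q,\dots,N$ for $\Lambda_N(y)$. We get
\[
\Lambda_N(0)+\Lambda_N(y)\ge(d+2b-o(1))N=(\Gamma(\beta,d)-o(1))N.
\]

\emph{Case $d<2\beta/3$.} Here $N=r$ and $|\eta|=o(e^{-dr})$. The only remaining
index is $n=r-q$, and $\|y+n\alpha\|\asymp e^{-dr}$, which proves \eqref{dd}.
Keeping the indices $q$ and $r$ in Lemma \ref{product}, we get
\[
\Lambda_q(0)+\Lambda_q(y)\ge(\beta+d/2-o(1))q=(\Gamma(\beta,d)-o(1))q.
\]

Let $2\theta\in\bigcap I_i$. By the choice of $I_0$ and \eqref{dd}, we have
$2\theta\notin\alpha\Z+\Z$ and $\delta(\alpha,\theta)\le d$. The indices $N_i$ give
$\delta(\alpha,\theta)=d$. The last two displays give $\gamma\ge\Gamma(\beta,d)$,
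and equality follows from the upper bound. \qed

\end{document}
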